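\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\iv}{^{-1}}
\newcommand{\sg}[1]{\langle #1\rangle^{+}}

\begin{document}

\title[Contours, unique products and congruence subgroups]{Contours in small cancellation groups, unique products and congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when two relator cycles in the Cayley graph of a torsion-free $C'(1/8)$--group have no unique product. This happens for exactly one pattern of relators, and the pattern is compatible with arbitrarily small cancellation. Hence, for every $\lambda>0$, there is a torsion-free group with two generators and two relators that satisfies the classical condition $C'(\lambda)$ and fails the unique product property. This solves Problem 11.40 of the Kourovka Notebook in the negative.

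The same pattern yields a residually finite $C'(\lambda)$--group in which no finite index subgroup has unique products. It also shows that the property fails for infinitely many closed hyperbolic $3$--manifold groups, and for all congruence subgroups of $\SL_m(\Z_p)$, $m\geqslant 2$.
\end{abstract}

\maketitle

\section{Introduction}

A group has the \emph{unique product property} if, for any two non-empty finite subsets $A$ and $B$, some element can be written in exactly one way as $pq$ with $p\in A$ and $q\in B$. This is the standard combinatorial reason for a group algebra to have no zero divisors and only trivial units. Left-orderable groups have the property, and groups with torsion do not. Torsion-free groups without it have been hard to find. The first were built by Rips and Segev \cite{RS}. Promislow \cite{Pr} then found a virtually abelian one, which later carried Gardam's counterexample to the unit conjecture \cite{Ga}. Further examples are due to Carter \cite{Ca}.

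Negative curvature tends to produce unique products: a group has them if it acts on a hyperbolic space with all translation lengths large enough \cite{De,Bo}. On the other hand, Steenbock \cite{St} recast the Rips--Segev groups as \emph{graphical} small cancellation quotients of free products, and this led to many hyperbolic groups without unique products \cite{AS,GMS}. In those constructions the relators are all the cycles of a graph with many branch points, so they overlap heavily. For the \emph{classical} condition, S.\,V.~Ivanov posed the following problem in 1990 \cite[Problem 11.40]{Ko}: must a torsion-free group satisfying $C'(\lambda)$, with $\lambda\ll1$, have the unique product property?

We show that the answer is negative, see Section \ref{subsec:first}. The obstruction we find also applies to two classes of linear groups, see Section \ref{subsec:appl}.

\subsection{Main technical tool: the turns of a contour}\label{subsec:tool}

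A \emph{contour} is a loop in the Cayley graph labeled by a relator. In their work on Rapid Decay, Arzhantseva and Dru\c tu \cite{AD} show that contours, and suitable chains of contours, are convex. They then bound the number of factorizations of a group element by examining how such sets meet.

We study the smallest number of factorizations rather than the largest, and use their convexity lemma in Section \ref{sec:convex}. For convex sets, the existence of a unique product depends only on the edges leaving a single pair of vertices (Proposition \ref{prop:convex}). For two contours it thus becomes a condition on the two-letter subwords of the relators, and this condition can be solved completely (Theorem \ref{thm:contours}). Unique products fail for just one pattern, and that pattern is an obstruction in every group.

We write $\sg{g,h}$ for the set of non-empty products of $g$ and $h$, with no inverses allowed.

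\begin{thm}\label{thm:crit}
Let $a$ and $c$ be non-trivial elements of a group $G$. If
$$1\in\sg{c,\,ac}\qquad\text{and}\qquad 1\in\sg{c,\,a\iv c},$$
then $G$ does not have the unique product property.
\end{thm}

Obtaining a second factorization by moving along a label common to two sets is the mechanism of Rips and Segev \cite{RS}. The new point is that two simple cycles, with no branching, are enough to supply such a label everywhere.

\subsection{First result: small cancellation groups without unique products}\label{subsec:first}

\begin{thm}\label{thm:main}
For $N\geqslant 30$, the group
$$G_N=\big\langle\, a,c\ \big|\ ac\,ac^2\,ac^3\cdots ac^N,\ \ a\iv c\,a\iv c^2\,a\iv c^3\cdots a\iv c^N\,\big\rangle$$
is torsion-free and does not have the unique product property. The presentation satisfies $C'(\lambda)$ for every $\lambda>4/(N+3)$.
\end{thm}

The number of relators cannot be lowered, because torsion-free one-relator groups are locally indicable \cite{Br,Ho} and hence left-orderable \cite{BH}.

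By the theorems of Wise \cite{Wi} and Agol \cite{Ag}, a finitely presented $C'(1/6)$--group is virtually special. It therefore has an orderable subgroup of finite index \cite{DT}, and if it is torsion-free then its complex group algebra has no zero divisors \cite{Sc}. Thus $G_N$ has unique products virtually. For infinite presentations even this fails.

\begin{thm}\label{thm:infinite}
For every $\lambda>0$ there is a two-generator, torsion-free, residually finite $C'(\lambda)$--group in which no subgroup of finite index has the unique product property.
\end{thm}

For $\lambda\leqslant1/10$ these groups have Rapid Decay, by \cite{AD}. The closest earlier result is that of Gruber, Martin and Steenbock \cite{GMS}. For each fixed $d$, they construct a graphical small cancellation group whose subgroups of index at most $d$ have no unique products.

In the positive direction, we show that in a generic small cancellation group every pair of finite \emph{convex} sets has a unique product (Corollary \ref{cor:generic}). We do not settle the case of arbitrary sets.

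\begin{qn}
Does a generic finitely presented group, in the sense of \cite{AO}, have the unique product property? Does a group algebra of $G_N$ contain non-trivial units?
\end{qn}

\subsection{Applications of the criterion}\label{subsec:appl}

Closed hyperbolic manifolds of large injectivity radius have \emph{diffuse} fundamental groups, and diffuse groups have unique products \cite{Bo}. Kionke and Raimbault \cite{KR} showed that the group of the Weeks manifold is not diffuse. To our knowledge, no hyperbolic $3$--manifold group was known to fail the unique product property.

\begin{thm}\label{thm:mfd}
There are closed orientable hyperbolic $3$--manifolds of arbitrarily large volume whose fundamental groups do not have the unique product property.
\end{thm}

The principal congruence subgroups of $\SL_m(\Z_p)$, of level at least $p$ (at least $4$ if $p=2$), are torsion-free uniform pro-$p$ groups. Farkas and Linnell \cite{FL} ruled out zero divisors for such groups in characteristic zero. Craig and Linnell \cite{CL} studied whether uniform pro-$p$ groups have unique products, and proved that those with no non-abelian free subgroup do. In general they do not.

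\begin{thm}\label{thm:padic}
For every prime $p$ and every $m\geqslant2$, no open subgroup of $\SL_m(\Z_p)$ has the unique product property.
\end{thm}

\subsection{Plan of the paper}

Section \ref{sec:up} fixes the terminology and proves Theorem \ref{thm:crit}. Section \ref{sec:sc} collects the facts we need from small cancellation theory. Section \ref{sec:convex} analyzes products of convex sets and shows that the pattern of Theorem \ref{thm:crit} is the only one available to contours. Theorems \ref{thm:main} and \ref{thm:infinite} are proved in Section \ref{sec:main}, and Theorems \ref{thm:mfd} and \ref{thm:padic} in Section \ref{sec:appl}. The last two sections do not depend on Section \ref{sec:convex}.

\section{Directions and the unique product property}\label{sec:up}

Let $A$ and $B$ be non-empty finite subsets of a group $G$. The factorizations $g=pq\iv$ with $p\in A$ and $q\in B$ correspond bijectively to the points $p\in A\cap gB$.

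\begin{defn}[Unique product]
The pair $(A,B)$ \emph{has a unique product} if $|A\cap gB|=1$ for some $g\in G$.
\end{defn}

Replacing $B$ by $B\iv$, we see that $G$ has the unique product property if and only if every pair has a unique product. The property passes to subgroups.

\begin{defn}[Directions]
Fix a subset $S\subseteq G\setminus\{1\}$. The set of \emph{directions} of $A$ at a point $p\in A$ is
$$D_A(p)=\{s\in S\mid ps\in A\}.$$
\end{defn}

\begin{lem}\label{lem:dir}
If $D_A(p)\cap D_B(q)\neq\emptyset$ for all $p\in A$ and $q\in B$, then $(A,B)$ has no unique product.
\end{lem}

\begin{proof}
Let $p=gq$ be a point of $A\cap gB$, and let $s\in D_A(p)\cap D_B(q)$. Then $ps=g(qs)$ is another point of $A\cap gB$.
\end{proof}

\begin{defn}[Turns]
The \emph{turn} of a reduced two-letter word $st$ is the set $\{s\iv,t\}$. The turns of a word, or of a cyclic word, are the turns of its two-letter subwords.
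\end{defn}

If a path in $A$ enters a point $p$ by the letter $s$ and leaves it by the letter $t$, where $s\iv,t\in S$, then $D_A(p)$ contains the turn of $st$.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Let $u$ be a non-empty concatenation of the words $c$ and $ac$ that represents $1$. Let $v$ be such a concatenation of $c$ and $a\iv c$. Let $A$ and $B$ be the sets of elements represented by the prefixes of $u$ and of $v$, respectively, and take $S=\{a^{\pm1},c^{\pm1}\}$.

The path labeled by $u$ is closed, so every $D_A(p)$ contains a turn of the cyclic word $u$. Likewise, every $D_B(q)$ contains a turn of the cyclic word $v$. The possible two-letter subwords and their turns are as follows:
$$
\begin{array}{llll}
u:\quad & cc\mapsto\{c\iv,c\},\quad & ca\mapsto\{c\iv,a\},\quad & ac\mapsto\{a\iv,c\};\\[3pt]
v:\quad & cc\mapsto\{c\iv,c\},\quad & ca\iv\mapsto\{c\iv,a\iv\},\quad & a\iv c\mapsto\{a,c\}.
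\end{array}
$$
Take one turn from each row. They share $c$ or $c\iv$, with two exceptions. The turns $\{c\iv,a\}$ and $\{a,c\}$ share $a$, and the turns $\{a\iv,c\}$ and $\{c\iv,a\iv\}$ share $a\iv$. Lemma \ref{lem:dir} now applies.
\end{proof}

\section{Preliminaries on small cancellation presentations}\label{sec:sc}

We consider presentations with finitely many generators and a possibly infinite set of cyclically reduced relators. No relator is a cyclic shift of another relator or of its inverse.

\begin{defn}[The condition $C'(\lambda)$]
A \emph{piece} is a word that occurs at two different places in the cyclic words $r^{\pm1}$, where $r$ ranges over the relators. The presentation satisfies $C'(\lambda)$ if every piece occurring in $r^{\pm1}$ has length less than $\lambda|r|$.
\end{defn}

As in \cite{AD}, for $\lambda\leqslant 1/8$ this definition excludes proper powers as relators. Apart from that, it is the condition of \cite[Chapter V]{LS}. We use the following known results.

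\begin{thm}\label{thm:facts}
Let $G$ be given by a $C'(1/8)$ presentation.
\begin{enumerate}
\item\label{green} \textup{(Greendlinger, \cite[Theorem V.4.4]{LS})} Every non-empty reduced word representing $1$ contains a subword of some cyclic word $r^{\pm1}$ of length greater than $\frac58|r|$.
\item\label{tf} \textup{(\cite[Theorem V.10.1]{LS})} The group $G$ is torsion-free.
\item\label{conv} \textup{(\cite[Lemma 4.2]{AD})} Every contour is a simple loop, and it contains every geodesic joining two of its points.
\item\label{rf} \textup{(\cite{Wi,Ag})} If the presentation is finite, then $G$ is residually finite.
\end{enumerate}
\end{thm}

\section{Products of convex sets in small cancellation groups}\label{sec:convex}

\begin{convention}
In this section $G$ is given by a $C'(1/8)$ presentation whose relators have length greater than $8$. The set $S$ consists of the generators and their inverses, and $X$ is the Cayley graph. By Theorem \ref{thm:facts}\eqref{green}, $X$ has no loops or multiple edges.
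\end{convention}

A set of vertices is \emph{convex} if it contains all the vertices of every geodesic joining two of its points. For convex sets, Lemma \ref{lem:dir} has a converse.

\begin{prop}\label{prop:convex}
Let $A$ and $B$ be non-empty finite convex sets. Then $(A,B)$ has a unique product if and only if $D_A(p)\cap D_B(q)=\emptyset$ for some $p\in A$ and $q\in B$.
\end{prop}

\begin{proof}
One implication is Lemma \ref{lem:dir}. For the other, suppose that $D_A(p)\cap D_B(q)=\emptyset$ and put $g=pq\iv$. If $A\cap gB$ contained a point $p'\neq p$, then a geodesic from $p$ to $p'$ would have all its vertices in both $A$ and $gB$. Its first letter would lie in $D_A(p)\cap D_B(q)$. Hence $A\cap gB=\{p\}$.
\end{proof}

\begin{thm}\label{thm:contours}
Let $A$ and $B$ be the vertex sets of contours labeled by $r$ and $r'$. The pair $(A,B)$ has no unique product if and only if there are letters $a,c\in S$, with $a\neq c^{\pm1}$, such that, after cyclic shifts and inversions, $r$ is a concatenation of the words $c$ and $ac$, and $r'$ is a concatenation of the words $c$ and $a\iv c$.
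\end{thm}

\begin{proof}
By Theorem \ref{thm:facts}\eqref{conv}, the sets $A$ and $B$ are convex, and their sets of directions are exactly the turns of the cyclic words $r$ and $r'$. By Proposition \ref{prop:convex}, there is no unique product if and only if
\begin{equation}\label{eq:cross}
\text{every turn of $r$ meets every turn of $r'$.}
\end{equation}
Relators of the stated form satisfy \eqref{eq:cross}, by the table in Section \ref{sec:up}.

Conversely, assume \eqref{eq:cross}. Let $W$ be the Whitehead graph of $r$. Its vertex set is $S$, and its edges are the turns of $r$, counted with multiplicity. The vertices $s$ and $s\iv$ have the same degree, namely the number of occurrences of $s^{\pm1}$ in $r$. Let $W'$ be the Whitehead graph of $r'$.

\medskip
\noindent\emph{Step 1: only two generators occur.}
Suppose that $W$ has no two disjoint edges. Ignoring multiplicities and isolated vertices, $W$ is then a triangle or a star. A triangle is impossible, because the non-isolated vertices come in inverse pairs. If every edge contains $s$, then by the equality of degrees every edge also contains $s\iv$. Then $r$ is a proper power of $s^{\pm1}$, which is excluded.

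So $W$ has two disjoint edges, and so does $W'$. By \eqref{eq:cross}, every edge of $W'$ lies in the union of two disjoint edges of $W$, and vice versa. Hence both graphs have the same four non-isolated vertices, say $a^{\pm1}$ and $c^{\pm1}$.

\medskip
\noindent\emph{Step 2: the signs.}
Consider the two pairs of disjoint edges
$$M_+=\big\{\{a\iv,c\},\{a,c\iv\}\big\},\qquad M_-=\big\{\{a,c\},\{a\iv,c\iv\}\big\}.$$
Add and subtract the equations $\deg a=\deg a\iv$ and $\deg c=\deg c\iv$. This shows that, in each of the two graphs, the edges of $M_+$ have equal multiplicities, and so do the edges of $M_-$.

Each relator involves both generators, so each graph contains $M_+$ or $M_-$. By \eqref{eq:cross} they cannot contain the same pair. After replacing $a$ by $a\iv$ if necessary, $W$ has no edge of $M_-$ and $W'$ has no edge of $M_+$. This means that one of $r^{\pm1}$ is a positive word in $a,c$, and one of $(r')^{\pm1}$ is a positive word in $a\iv,c$.

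\medskip
\noindent\emph{Step 3: the squares.}
The cyclic word $r$ is not a power of $ac$, and $r'$ is not a power of $a\iv c$. So each graph contains one of the edges $\{a,a\iv\}$ and $\{c,c\iv\}$. These two edges are disjoint. By \eqref{eq:cross}, one of them therefore lies in neither graph.

If that edge is $\{a,a\iv\}$, then $a^{\pm2}$ occurs in neither relator, and the relators have the stated form. If it is $\{c,c\iv\}$, we invert $r'$ and exchange the names of $a$ and $c$.
\end{proof}

For general convex sets, a similar condition must hold on more than half of each of two relators.

\begin{prop}\label{prop:half}
Suppose that some pair $(A,B)$ of non-empty finite convex sets has no unique product. Then there are words $w$ and $w'$ such that every turn of $w$ meets every turn of $w'$, and each of them is a subword of a cyclic word $r^{\pm1}$ of length greater than $|r|/2$, for some relator $r$.
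\end{prop}

\begin{proof}
By Proposition \ref{prop:convex}, every $D_A(p)$ meets every $D_B(q)$. It is therefore enough to find a word $w$ of the required kind whose turns are all of the form $D_A(p)$, and to do the same for $B$.

Let $Y$ be the subgraph of $X$ spanned by $A$. If $D_A(p)\subseteq\{s\}$ for some $p$, then $Bs\subseteq B$, so $s$ has finite order. This is impossible, so every vertex of $Y$ has degree at least $2$.

We build an infinite non-backtracking path $\gamma$ in $Y$, one edge at a time. At a given moment, call a contour $t$ \emph{active} if the last $\lceil |t|/8\rceil$ edges of $\gamma$ lie on $t$. By the condition $C'(1/8)$, at most one contour is active. If $t$ is active and $Y$ has an edge at the current vertex that is not on $t$, we take such an edge. Otherwise we take any edge of $Y$ that does not backtrack.

Since $Y$ is finite, $\gamma$ has a closed subpath. By Theorem \ref{thm:facts}\eqref{green}, it has a subpath $\beta$ that lies on a contour $t$ and has length greater than $\frac58|t|$. Number the vertices of $\beta$ from $0$ to $|\beta|$. At each vertex with number between $\lceil|t|/8\rceil$ and $|\beta|-1$, the contour $t$ was active and $\gamma$ nevertheless stayed on $t$. So these vertices have degree $2$ in $Y$. They are the interior vertices of a subpath of $\beta$ of length
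$$|\beta|-\lceil|t|/8\rceil+1>|t|/2,$$
and we let $w$ be its label.
\end{proof}

\begin{cor}\label{cor:generic}
Let $x$ and $y$ be distinct generators. Suppose that, for every relator $r$, each subword of the cyclic word $r$ longer than $|r|/2$ contains both $x^2$ and $y^2$. Then every pair of non-empty finite convex sets has a unique product.
\end{cor}

\begin{proof}
Otherwise, in Proposition \ref{prop:half}, the word $w$ would have the turn $\{x,x\iv\}$ and the word $w'$ would have the disjoint turn $\{y,y\iv\}$.
\end{proof}

The hypotheses hold with probability tending to $1$ for a fixed number of random relators of growing length, that is, in the model of \cite{AO}.

\section{Proof of the main theorems}\label{sec:main}

For $N\geqslant2$, put
$$u_N(a,c)=ac\,ac^2\cdots ac^N,\qquad v_N(a,c)=a\iv c\,a\iv c^2\cdots a\iv c^N.$$
The first word is a concatenation of $c$ and $ac$, and the second is a concatenation of $c$ and $a\iv c$.

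\begin{lem}\label{lem:pieces}
Let $(k_n)$ be a finite or infinite sequence of positive integers with $k_{n+1}>Nk_n$. Then the presentation
\begin{equation}\label{eq:pres}
\big\langle\, x,y\ \big|\ u_N(x^{k_n},y^{k_n}),\ v_N(x^{k_n},y^{k_n})\ \text{ for all } n\,\big\rangle
\end{equation}
satisfies $C'(\lambda)$ for every $\lambda>4/(N+3)$.
\end{lem}

\begin{proof}
Fix $k=k_n$. The two relators with this value of $k$ have length $kN(N+3)/2$. Each of them, and each of their inverses, is a cyclic word in which the syllable $x^{\varepsilon k}$ alternates with the syllables $y^{\delta jk}$, $1\leqslant j\leqslant N$. The signs $(\varepsilon,\delta)$ are constant along the word, and they are different for the four words.

A subword that meets two $x$--syllables contains some $x^{\varepsilon}y^{\delta jk}x^{\varepsilon}$. The intervals $[k_n,Nk_n]$ are pairwise disjoint, so the number $jk$ determines both $n$ and $j$. Hence this subword occurs at only one place.

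A piece therefore meets at most one $x$--syllable, and its length is at most $(N-1)k+k+Nk=2Nk$. The ratio of this length to the length of the relator is $4/(N+3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:pieces}, with the single exponent $k_1=1$, gives the small cancellation condition. For $N\geqslant30$ we have $4/(N+3)<1/8$. By Theorem \ref{thm:facts}, the group $G_N$ is then torsion-free, and $a$ and $c$ are non-trivial in it. The two relators show that $1\in\sg{c,ac}$ and $1\in\sg{c,a\iv c}$, so Theorem \ref{thm:crit} applies.
\end{proof}

\begin{rmk}
The sets without a unique product are explicit. They are the set of prefixes of the first relator and the set of inverses of the prefixes of the second. Each has $N(N+3)/2$ elements.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Fix $N\geqslant30$ with $4/(N+3)<\lambda$. We choose the exponents $k_n$ inductively, starting from $k_1=1$.

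Suppose that $k_1,\dots,k_n$ have been chosen, and let $H_n$ be the corresponding group \eqref{eq:pres}. By Lemma \ref{lem:pieces} and Theorem \ref{thm:facts}\eqref{rf}, there is a homomorphism from $H_n$ onto a finite group $Q_n$ that is injective on the ball of radius $n$. Choose $k_{n+1}>Nk_n$ divisible by $k_n$, by $|Q_n|$ and by $(n+1)!$.

Let $H$ be the group \eqref{eq:pres} defined by the whole sequence. It satisfies $C'(\lambda)$ and $C'(1/8)$. So it is torsion-free, and $x$ and $y$ are non-trivial in it.

For $m>n$, the elements $x^{k_m}$ and $y^{k_m}$ are trivial in $Q_n$. Hence the map $H_n\to Q_n$ factors through $H$. A word of length at most $n$ that is non-trivial in $H$ is non-trivial in $H_n$, and therefore in $Q_n$. Thus $H$ is residually finite.

Finally, let $K$ be a subgroup of finite index $d$ in $H$. Since $d!$ divides $k_d$, the elements $a=x^{k_d}$ and $c=y^{k_d}$ belong to $K$. They are non-trivial and satisfy $u_N(a,c)=v_N(a,c)=1$. Theorem \ref{thm:crit} applies to $K$.
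\end{proof}

\section{Applications to linear groups}\label{sec:appl}

\subsection{A periodic recurrence}

Both applications come from a recurrence of Fibonacci type. Positivity of the relators in such cyclic presentations is a known source of non-orderability, see for instance \cite{DPT}. Here we combine the positive relation obtained by running the recurrence forwards with the one obtained by running it backwards.

\begin{lem}\label{lem:rec}
Let $k\geqslant2$, and let $(x_i)_{i\in\Z}$ be a periodic sequence in a group $G$ such that
\begin{equation}\label{eq:rec}
x_{i-1}\,x_i\iv\,x_{i+1}=x_i^{\,k+1}\qquad\text{for all } i.
\end{equation}
If $x_0$ and $x_1$ do not commute, then $G$ does not have the unique product property.
\end{lem}

\begin{proof}
Let $n\geqslant1$ be a period, and put $y_i=x_i\iv x_{i+1}$. The recurrence becomes
\begin{equation}\label{eq:xy}
x_{i+1}=x_iy_i,\qquad y_i=y_{i-1}x_i^{\,k}.
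\end{equation}
Put $c=x_0$ and $a=y_{-1}c$. Then $y_0=ac^{k-1}$ and $y_{-1}\iv=ca\iv$. Since $x_1=cac^{k-1}$ does not commute with $c$, both $a$ and $c$ are non-trivial.

As $k\geqslant2$, the elements $x_0$ and $y_0$ lie in $\sg{c,ac}$. By \eqref{eq:xy} and induction, so do $x_i$ and $y_i$ for all $i\geqslant0$. Hence
$$1=x_0\iv x_n=y_0y_1\cdots y_{n-1}\in\sg{c,ac}.$$

In the other direction, \eqref{eq:xy} gives $x_i=x_{i+1}y_i\iv$ and $y_{i-1}\iv=x_i^{\,k}y_i\iv$. The elements $x_0$ and $y_{-1}\iv$ lie in $\sg{c,ca\iv}$. By downward induction, so do $x_i$ and $y_i\iv$ for all $i<0$. Hence
$$1=x_0\iv x_{-n}=y_{-1}\iv y_{-2}\iv\cdots y_{-n}\iv\in\sg{c,ca\iv}.$$
Conjugating by $c$ gives $1\in\sg{c,a\iv c}$, and Theorem \ref{thm:crit} applies.
\end{proof}

\subsection{Hyperbolic $3$--manifolds}

\begin{proof}[Proof of Theorem \ref{thm:mfd}]
Let $\Sigma$ be a torus with one boundary component. Its fundamental group is free on $x,y$, with boundary word $xyx\iv y\iv$. The automorphism
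$$\psi(x)=xy,\qquad\psi(y)=y(xy)^2$$
fixes the boundary word, and it is induced by a product of Dehn twists. It acts on homology with trace $4$. By Thurston's theorem on fibered manifolds \cite{Th2}, the interior of the mapping torus $M$ is therefore hyperbolic of finite volume. We have
$$\pi_1M=\langle x,y,t\mid txt\iv=\psi(x),\ tyt\iv=\psi(y)\rangle,$$
where $t$ is represented by a simple closed curve in $\partial M$.

We apply the hyperbolic Dehn filling theorem \cite[Theorem 5.8.2]{Th1}. For all large $n$, filling $M$ along $t$ with cone angle $2\pi/n$ gives a closed orientable hyperbolic orbifold, whose singular set is the core of the filling. Its fundamental group is $\Gamma_n=\pi_1M/\langle\!\langle t^n\rangle\!\rangle$. Every element of finite order in $\Gamma_n$ is conjugate into $\langle t\rangle$, and the volume of the orbifold tends to that of $M$.

Let $K_n$ be the kernel of the map $\Gamma_n\to\Z/n\Z$ that sends $t$ to $1$ and $x,y$ to $0$. This map is injective on $\langle t\rangle$, so $K_n$ is torsion-free. Thus $K_n$ is the fundamental group of a closed orientable hyperbolic $3$--manifold, whose volume tends to infinity with $n$. The subgroup $\langle x,y\rangle$ is normal in $\Gamma_n$, and the quotient is generated by $t$. Hence $K_n=\langle x,y\rangle$.

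The elements $x_i=t^ixt^{-i}$ and $y_i=t^iyt^{-i}$ of $K_n$ are $n$--periodic in $i$. They satisfy \eqref{eq:xy}, and hence \eqref{eq:rec}, with $k=2$. The elements $x_0$ and $x_1$ generate the non-abelian group $K_n$, so they do not commute. Lemma \ref{lem:rec} applies.
\end{proof}

\subsection{Congruence subgroups}

Here we fix the period to be $4$ and let the exponent $k$ vary, in a $p$--adic imitation of Dehn filling.

\begin{proof}[Proof of Theorem \ref{thm:padic}]
An open subgroup of $\SL_m(\Z_p)$ contains an open subgroup $U$ of a copy of $\SL_2(\Z_p)$. So it suffices to treat $U$. In the algebra of $2\times2$ matrices over $\Q_p$, put
$$I=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad t=1+I.$$
Then $I^2=-1$, $J^2=1$, $IJ=-JI$, $t^4=-4$, and $t^{\pm1}Jt^{\mp1}=\pm IJ$.

\medskip
\noindent\emph{Step 1: a family of $4$--periodic sequences.}
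Let $\beta\in\Q_p$ be small and non-zero, and put $s=\beta^2$. Define $\alpha$ and $\gamma$ by
$$\alpha^2=\frac{(1+s)^3}{(1+s)^2+s^2},\qquad\gamma=-\frac{s\alpha}{1+s},$$
where $\alpha$ is the square root close to $1$. Both are analytic functions of $s$ near $0$. Put $z=\alpha+\gamma I$ and $\bar z=\alpha-\gamma I$. Then $z\bar z=1+s$ and $Jz=\bar zJ$. Define
$$x_0=z+\beta J,\qquad x_i=t^ix_0t^{-i}.$$
We have $\det x_0=z\bar z-s=1$, $x_0\iv=\bar z-\beta J$, and $x_{\pm1}=z\pm\beta IJ$.

The sequence $(x_i)$ has period $4$, and it lies in $U$ once $\beta$ is small enough. The traceless parts of $x_0$ and $x_1$ are $\gamma I+\beta J$ and $\gamma I+\beta IJ$. They are linearly independent, so $x_0$ and $x_1$ do not commute.

\medskip
\noindent\emph{Step 2: the element $L=x_{-1}x_0\iv x_1$.}
Multiplying out, we find
$$x_{-1}x_0\iv=(1+s+sI)-\beta z(1+I)J,\qquad L=z(1+2sI)-(1+2s)\beta J.$$
By the choice of $\gamma$, the coefficient of $I$ in $L$ is $\gamma+2s\alpha=-(1+2s)\gamma$. Put $V=\gamma I+\beta J$. Then
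$$x_0=\alpha+V,\qquad L=\alpha'-(1+2s)V,$$
where $\alpha'$ is a scalar close to $1$. The square of $V$ is the scalar $q=s-\gamma^2=s+O(s^2)$.

\medskip
\noindent\emph{Step 3: choosing the exponent.}
Let $f(T)=1-T/6+\cdots$ be the power series with $\operatorname{arcsinh}T=Tf(T^2)$. It converges $p$--adically near $0$. For a small traceless matrix $Z$ we have
$$\log\big(\sqrt{1+Z^2}+Z\big)=f(Z^2)\,Z.$$
Both $x_0$ and $L$ are of this form, because they are close to $1$ and have determinant $1$. Therefore $\log L=\kappa(s)\log x_0$, where
$$\kappa(s)=-(1+2s)\,\frac{f\big((1+2s)^2q\big)}{f(q)}=-1-2s+O(s^2).$$

By the inverse function theorem, $\kappa$ maps a small ball about $0$ homeomorphically onto a neighborhood of $-1$ in $\Z_p$. The squares of small non-zero elements $\beta$ form a non-empty open subset of this ball. Their image under $\kappa$ is then a non-empty open subset of $\Z_p$, so it contains an integer $k+1\geqslant3$.

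For the corresponding $\beta$ we have $L=x_0^{k+1}$. Conjugating by the powers of $t$ gives \eqref{eq:rec} for every $i$, and Lemma \ref{lem:rec} applies to $U$.
\end{proof}

\end{document}
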